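\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{claim}[theorem]{Claim}

\def\N{\mathbb N}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\F{\mathbb F}
\def\M{\mathfrak M}
\def\SO{\mathcal N_2}

\DeclareMathOperator{\Cent}{Cent}
\DeclareMathOperator{\Norm}{Norm}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\supp}{supp}

\title{Is the first order theory of $\Gal(\overline{\Q}/\Q)$ decidable?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that the absolute Galois group of $\Q$, regarded as a group with no topology, interprets full second order arithmetic. In particular, its first order theory is undecidable. The same formulas work for the absolute Galois groups of all global fields and non-archimedean local fields, and for all non-abelian free profinite groups. We also show that the first order theory of the absolute Galois group of a number field determines the zeta function of the field.
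\end{abstract}

\section{Introduction}

Let $G_K$ denote the absolute Galois group of a field $K$. By the theorem of Neukirch and Uchida, a number field $K$ can be recovered from the topological group $G_K$. Here we forget the topology and allow only first order statements in the language of groups. Our starting point is the following question:

\begin{question}\label{q:main}
Is the first order theory of $G_\Q$ decidable? Is the first order theory of a non-abelian free profinite group decidable?
\end{question}

The second half is the profinite version of Tarski's problem, which for discrete free groups has a positive answer \cite{KM}. The theory of a finitely generated profinite group is known to determine the group \cite{JL}, and in some cases one sentence suffices \cite{NST}. For $G_\Q$, Miller \cite{Mi} studied the complexity of definable sets and Skolem functions. He raised the problem of whether the countable subgroups defined by a complexity bound, such as the group of computable automorphisms of $\overline{\Q}$, are elementary subgroups; see \cite{Bl} for other profinite groups. As far as we know, both halves of Question \ref{q:main} were open.

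Let $\SO=(\N,\mathcal P(\N);+,\cdot,\in)$ be the standard model of second order arithmetic. We prove:

\begin{theorem}\label{thm:main}
Let $\mathcal C$ be the class consisting of
\begin{enumerate}
\item the groups $G_K$, where $K$ is a field that has a discrete valuation with finite residue field, and
\item the projective profinite groups that map continuously onto the free prosolvable group of rank two.
\end{enumerate}
Then $\mathcal C$ interprets $\SO$ uniformly.
\end{theorem}

The meaning of the last word is given in Definition \ref{def:uniform}. The fields in the first item include the non-archimedean local fields and all infinite finitely generated fields, since each of the latter embeds in a local field with a non-trivial induced valuation. The second item includes the free profinite and the free prosolvable groups of every rank greater than one.

\begin{corollary}\label{cor:theory}
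The first order theory of every group in $\mathcal C$ is undecidable. If $G$ is the absolute Galois group of a number field, or a free profinite group of finite rank at least two, then its theory is many-one equivalent to the theory of $\SO$.
\end{corollary}

Thus $G_{\Q_p}$ is undecidable although the field $\Q_p$ is decidable \cite{AK}. For Miller's problem we get a negative answer:

\begin{corollary}\label{cor:miller}
The groups of computable, of arithmetical, and of hyperarithmetical automorphisms of $\overline{\Q}$ are not elementarily equivalent to $G_\Q$. The same holds for every countable subgroup of $G_\Q$ that has an enumeration definable without parameters in $\SO$.
\end{corollary}

The elements that we construct also give a first order form of part of the Neukirch--Uchida theorem:

\begin{theorem}\label{thm:zeta}
If $K,L$ are number fields and $G_K,G_L$ are elementarily equivalent, then $\zeta_K=\zeta_L$. If, in addition, $K$ is Galois over $\Q$, then $K\cong L$.
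\end{theorem}

The plan of the proof of Theorem \ref{thm:main} comes from the work of Avni and Meiri \cite{AM} on the groups $\mathrm{PSL}_n(O)$. They cut out a copy of the additive group of $O$ as the center of a centralizer. They then show that the congruence subgroups attached to maximal ideals form a uniformly definable family, so that one can quantify over primes. In our setting, the center of a centralizer is a lift $A$ of tame inertia, and the primes are the maximal open subgroups of $A$. We define these subgroups using centralizers of wild inertia elements. The action of Frobenius gives a relation between primes that is rich enough to code pairs, and compactness gives all sets of primes. The proof of Theorem \ref{thm:zeta} also uses Neukirch's method of locating decomposition groups by Brauer groups.

Unlike \cite{AM}, we obtain an interpretation and not a bi-interpretation. The method needs more than one prime and says nothing about free pro-$p$ groups. Our results also do not concern the language of finite quotients introduced in \cite{CDM}.

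\section{Model theory preliminaries}

\begin{definition}\label{def:uniform}
A class $\mathcal C$ of groups \emph{interprets $\SO$ uniformly} if there are a formula $\delta(\underline y)$ and a finite list of formulas with parameter variables $\underline y$, all in the language of groups, such that the following holds for every $G\in\mathcal C$. Some tuple of $G$ satisfies $\delta$, and, for every such tuple, the list defines an interpretation of $\SO$ in $G$.
\end{definition}

\begin{definition}\label{def:grid}
Let $\preceq$ be a binary relation on a set $\M$, and let $X,X'$ be disjoint subsets of $\M$. An element $M\in\M$ is a \emph{label} of $(x,x')\in X\times X'$ if
\[
\{y\in X\cup X'\mid y\preceq M\}=\{x,x'\}.
\]
The pair $(X,X')$ is a \emph{grid} if every element of $X\times X'$ has a label.
\end{definition}

The next lemma is a standard coding argument.

\begin{lemma}\label{lem:grid}
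There are a formula $\delta_0$ and a list of formulas with the following properties for every structure of the form $(\M,\mathcal P(\M);\preceq,\in)$. For every tuple satisfying $\delta_0$, the list defines an interpretation of $\SO$. If there is a grid $(X,X')$ with $X$ and $X'$ countably infinite, then some tuple satisfies $\delta_0$.
\end{lemma}

\begin{proof}
Let $(X,X')$ be a grid. A subset $Y\subseteq\M$ codes the set of pairs that have a label in $Y$. An element labels at most one pair, so every subset of $X\times X'$ has a code. Given a code $Y_1$ of a bijection $X\to X'$, we can therefore quantify over all binary relations on $X$.

Let $\delta_0(X,X',Y_1,Y_2)$ say the following: $(X,X')$ is a grid; $Y_1$ codes a bijection; $Y_2$ codes an injective function $s:X\to X$ whose image omits exactly one point, denoted by $0$; and $X$ is the only subset of $X$ that contains $0$ and is closed under $s$. These conditions can be met if the grid has countably infinite sides. Whenever they hold, $(X,0,s)$ is isomorphic to $\N$ with its successor function.

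Now $m+n=k$ if and only if there is a function $f:X\to X$ with $f(0)=m$, $f\circ s=s\circ f$, and $f(n)=k$. Similarly, $mn=k$ if and only if there is $f$ with $f(0)=0$, $f(s(t))=f(t)+m$ for all $t$, and $f(n)=k$. The subsets of $X$ interpret $\mathcal P(\N)$.
\end{proof}

\section{Notation}\label{sec:notation}

\begin{enumerate}
\item In a profinite group, $\langle x\rangle$ is the closed subgroup generated by $x$, and orders are supernatural numbers. If $B$ is a profinite abelian group, $B^m$ is the subgroup of $m$-th powers and $B_\ell$ is the Sylow $\ell$-subgroup.
\item For a profinite group $G$ and $\tau\in G$, put $A(\tau)=Z(\Cent_G(\tau))$. This is a closed abelian subgroup containing $\tau$.
\item Consider the proper subgroups of $A(\tau)$ of the form $A(\tau)\cap\Cent_G(u)$, with $u\in G$. Let $\M(\tau)$ be the set of maximal members of this family. All of them are closed.
\item For $z\in A(\tau)$, put $\supp(z)=\{M\in\M(\tau)\mid z\notin M\}$. We call $\tau$ \emph{separating} if every one-element subset of $\M(\tau)$ is the support of some $z\in A(\tau)$.
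\item For $M\in\M(\tau)$, put
\[
N(M)=\{g\in\Norm_G(A(\tau))\mid gzg^{-1}z^{-1}\in M\text{ for all }z\in A(\tau)\}.
\]
Write $M\preceq M'$ if $N(M')\subseteq N(M)$.
\item We call $\tau$ a \emph{coding element} if it is separating and $(\M(\tau),\preceq)$ has a grid with countably infinite sides.
\end{enumerate}

Representing $M\in\M(\tau)$ by any $u$ with $M=A(\tau)\cap\Cent_G(u)$, the notions in items 2--5 are given by first order formulas that do not depend on $G$.

\section{Lemmas on profinite groups}

We use the following standard facts, for which see \cite{RZ}.
\begin{itemize}
\item (Schur--Zassenhaus) A closed normal pro-$p$ subgroup $P$ of index prime to $p$ has a closed complement, and any two closed complements are conjugate under $P$.
\item A profinite group is projective if and only if, for every prime $r$, its Sylow $r$-subgroups are free pro-$r$. Closed subgroups of projective groups are projective, and a continuous epimorphism onto a projective group has a continuous homomorphic section.
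\item Free prosolvable groups are projective. The maximal pro-$p$ quotient of a projective group is free pro-$p$. A free pro-$p$ group of rank greater than one is not solvable and has trivial center.
\end{itemize}

\begin{lemma}\label{lem:subsets}
If $\tau$ is a separating element of a profinite group, then every subset of $\M(\tau)$ is the support of an element of $A(\tau)$.
\end{lemma}

\begin{proof}
Let $Y\subseteq\M(\tau)$. For $M\in Y$, choose $z_M$ with $\supp(z_M)=\{M\}$. Consider the closed sets $z_MM$, for $M\in Y$, and $M$, for $M\in\M(\tau)\smallsetminus Y$. If $Y_0\subseteq Y$ is finite, then $\prod_{M\in Y_0}z_M$ lies in $z_MM$ for each $M\in Y_0$, and in each $M\notin Y$. By compactness, some $z\in A(\tau)$ lies in all of these closed sets. Its support is $Y$.
\end{proof}

\begin{lemma}\label{lem:criterion}
Let $G$ be a profinite group, let $\tau\in G$, let $A=\langle\tau\rangle$, and let $\Pi$ be the set of primes dividing $|A|$. Assume that:
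\begin{enumerate}
\item $A(\tau)=A$.
\item For every $\ell\in\Pi$ there is $u\in G$ with $A\cap\Cent_G(u)=A^\ell$.
\item The image of $\Norm_G(A)$ in $\Aut(A)$ is topologically generated by one element $\sigma$. Denote by $o(\ell)$ the order of $\sigma$ as an automorphism of $A/A^\ell$.
\item There is an infinite set $R$ of primes such that the image of $o:\Pi\to\N$ contains $R$ and all products of two distinct elements of $R$.
\end{enumerate}
Then $\tau$ is a coding element.
\end{lemma}

\begin{proof}
Every proper closed subgroup of $A$ lies in some $A^\ell$, so $\M(\tau)=\{A^\ell\mid\ell\in\Pi\}$. A generator of $A_\ell$ has support $\{A^\ell\}$, so $\tau$ is separating.

The set $N(A^\ell)$ is the preimage in $\Norm_G(A)$ of the unique open subgroup of index $o(\ell)$ in $\langle\sigma\rangle$. Hence $A^\ell\preceq A^{\ell'}$ if and only if $o(\ell)$ divides $o(\ell')$. Partition $R$ into two infinite sets $R_1,R_2$, and choose for each $r\in R$ a prime $\ell_r\in\Pi$ with $o(\ell_r)=r$. Put
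\[
X=\{A^{\ell_r}\mid r\in R_1\},\qquad X'=\{A^{\ell_r}\mid r\in R_2\}.
\]
If $r\in R_1$, $r'\in R_2$, and $o(\ell)=rr'$, then $A^\ell$ is a label of $(A^{\ell_r},A^{\ell_{r'}})$. So $(X,X')$ is a grid.
\end{proof}

The following is the usual lifting of fixed points under a coprime action.

\begin{lemma}\label{lem:coprime}
Let $P$ be a closed normal pro-$p$ subgroup of a profinite group, and let $B$ be a closed subgroup of order prime to $p$. Let $P_0$ be an open normal subgroup of $P$ that is normalized by $B$. Then every $B$-fixed element of $P/P_0$ lifts to $\Cent_P(B)$.
\end{lemma}

\begin{proof}
If $uP_0$ is fixed by $B$, then $B$ and $u^{-1}Bu$ are complements to $P_0$ in $P_0B$. They are conjugate under $P_0$, so some $u'\in uP_0$ normalizes $B$. Then $[u',B]\subseteq P\cap B=1$.
\end{proof}

\begin{definition}\label{def:tame}
Let $H$ be a profinite group, let $P$ be a closed normal subgroup that is free pro-$p$, and let $\tau\in H$. Put $A=\langle\tau\rangle$. We say that $(H,P,\tau)$ is a \emph{tame triple} if:
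\begin{enumerate}
\item $|A|$ is prime to $p$, the subgroup $PA$ is normal in $H$, and $H/PA$ acts faithfully on $PA/P\cong A$.
\item For every prime $\ell$ dividing $|A|$, the group $P$ has a finite continuous $A$-equivariant quotient on which $A^\ell$ acts trivially and $A$ does not.
\item $P$ has a finite non-cyclic continuous $A$-equivariant quotient on which $A$ acts trivially.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:tame}
Let $(H,P,\tau)$ be a tame triple and let $A=\langle\tau\rangle$.
\begin{enumerate}
\item $\Cent_P(\tau)\neq1$ and $Z(\Cent_H(\tau))=A$.
\item For every prime $\ell$ dividing $|A|$ there is $u\in P$ with $A\cap\Cent_H(u)=A^\ell$.
\item $\Norm_H(A)$ and $H/PA$ have the same image in $\Aut(A)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $H/PA$ acts faithfully, $\Cent_H(\tau)$ is contained in $PA$, and so it equals $\Cent_P(\tau)\times A$. The group $\Cent_P(\tau)$ is free pro-$p$. By Lemma \ref{lem:coprime} and the third condition of Definition \ref{def:tame}, it is not procyclic. Its center is therefore trivial, which proves (1).

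For (2), take a quotient as in the second condition and an element $v$ of it that is not fixed by $A$. By Lemma \ref{lem:coprime}, $v$ lifts to some $u\in\Cent_P(A^\ell)$. Then $A\cap\Cent_H(u)$ is a proper subgroup of $A$ containing $A^\ell$, and $A^\ell$ has prime index.

Finally, all $H$-conjugates of $A$ are complements to $P$ in $PA$, so they are conjugate under $P$. Thus $H=P\cdot\Norm_H(A)$, and (3) follows.
\end{proof}

We collect the facts on valued fields that will be needed. For the first one, due to F.~K.~Schmidt, see \cite[\S4.4]{EP}; for the others see \cite{Se} and \cite[Chapter VII]{NSW}.

\begin{theorem}\label{thm:local}
Let $K$ be a field with a discrete valuation whose residue field is $\F_q$, of characteristic $p$, and let $k$ be the completion. Fix an extension of the valuation to the separable closure, and let $D\supseteq I\supseteq P$ be the decomposition, inertia, and wild inertia subgroups of $G_K$.
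\begin{enumerate}
\item $D\cap gDg^{-1}=1$ for every $g\in G_K\smallsetminus D$. More generally, distinct non-trivial rank one valuations of the separable closure have decomposition groups with trivial intersection.
\item $D\cong G_k$, the group $P$ is free pro-$p$, $I/P\cong\prod_{\ell\neq p}\Z_\ell$, and $D/I\cong\widehat\Z$. The Frobenius generator of $D/I$ acts on $I/P$ as multiplication by $q$.
\item Let $L/k$ be a finite Galois extension, and let $U_L^i$ be its higher unit groups. The reciprocity map $L^\times\to G_L^{ab}$ is $\Gal(L/k)$-equivariant, and maps $U_L^1$ isomorphically onto the image of the wild inertia subgroup of $G_L$.
\end{enumerate}
\end{theorem}

By (1), the centralizer in $G_K$ of a non-trivial element of $D$ lies in $D$, and so does the normalizer of a non-trivial subgroup of $D$.

\section{Proof of Theorem \ref{thm:main}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
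We first reduce the theorem to the existence of coding elements.

\begin{claim}\label{claim:reduction}
The class of profinite groups that contain a coding element interprets $\SO$ uniformly.
\end{claim}

\begin{proof}
Let $\tau$ be any separating element of a profinite group $G$. Represent elements of $\M(\tau)$ as in \S\ref{sec:notation}, and represent subsets of $\M(\tau)$ by elements of $A(\tau)$, through their supports. By Lemma \ref{lem:subsets}, this is an interpretation of the full structure $(\M(\tau),\mathcal P(\M(\tau));\preceq,\in)$ in $G$, with parameter $\tau$, by formulas that do not depend on $G$.

Let $\delta(\tau,z_1,\dots,z_4)$ say that $\tau$ is separating, that $z_i\in A(\tau)$, and that the supports of the $z_i$ satisfy the formula $\delta_0$ of Lemma \ref{lem:grid}. By that lemma, every tuple satisfying $\delta$ gives an interpretation of $\SO$, and there is such a tuple if $G$ has a coding element.
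\end{proof}

\begin{claim}\label{claim:galois}
In the notation of Theorem \ref{thm:local}, let $A$ be a closed complement to $P$ in $I$, and let $\tau$ be a generator of $A$. Then $A(\tau)=A$, the image of $\Norm_{G_K}(A)$ in $\Aut(A)$ is topologically generated by multiplication by $q$, and $\tau$ is a coding element of $G_K$.
\end{claim}

\begin{proof}
We check that $(D,P,\tau)$ is a tame triple. The order of $q$ modulo $q^n-1$ is $n$, so $D/I$ acts faithfully on $I/P$.

Let $m$ be either $1$ or a prime different from $p$. Choose an unramified extension $k'\neq k$ of finite degree that contains the $m$-th roots of unity. Let $\varpi$ be a uniformizer of $k$, and put $L=k'(\varpi^{1/m})$. The extension $L/k$ is Galois and tamely ramified, so $P$ is also the wild inertia subgroup of $G_L$. By Theorem \ref{thm:local}(3), $V=U_L^1/U_L^2$ is an $A$-equivariant quotient of $P$.

The map $1+x\varpi^{1/m}\mapsto\bar x$ identifies $V$ with the additive group of the residue field of $k'$. This group is not cyclic, because $k'\neq k$. The element $\tau$ acts trivially on the residue field and multiplies $\varpi^{1/m}$ by a primitive $m$-th root of unity. Hence $\tau$ acts on $V$ with order exactly $m$. Taking $m=\ell$ and $m=1$ gives the second and third conditions of Definition \ref{def:tame}.

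The centralizer of $\tau$ and the normalizer of $A$ in $G_K$ lie in $D$. So Lemma \ref{lem:tame} gives the first three hypotheses of Lemma \ref{lem:criterion}, where $\sigma$ is multiplication by $q$, and $o(\ell)$ is the order of $q$ modulo $\ell$. By Zsigmondy's theorem \cite{Zs}, every integer $n>6$ is the order of $q$ modulo some prime $\ell\neq p$. Thus the fourth hypothesis holds with $R$ the set of primes greater than $6$.
\end{proof}

The triple $(D,P,\tau)$ cannot be found inside a projective group, so for the second item of the theorem we build a substitute. Let $R$ be the set of primes congruent to $3$ modulo $4$, and let $\Pi$ be the set of primes congruent to $1$ modulo $4$. Let $n$ range over the integers greater than one all of whose prime factors lie in $R$. By Dirichlet's theorem, we can choose pairwise distinct primes $\ell_n\equiv1\pmod{4n}$.

Put $A=\prod_{\ell\in\Pi}\Z_\ell$. Let $\sigma\in\Aut(A)$ act on $\Z_{\ell_n}$ as multiplication by a primitive $n$-th root of unity, and trivially on the remaining factors. Then $\Sigma=\langle\sigma\rangle$ is isomorphic to $\prod_{r\in R}\Z_r$, and $T=A\rtimes\Sigma$ is a two-generated metabelian profinite group of odd order.

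Let $F$ be the free prosolvable group of rank two, and let $J$ be the kernel of a continuous epimorphism $F\to T$. Let $P=J/J_0$ be the maximal pro-$2$ quotient of $J$, and put $H=F/J_0$. By Schur--Zassenhaus, we may write $H=P\rtimes T$. Let $\tau$ be a generator of $A$.

\begin{claim}\label{claim:model}
$H$ is projective and $(H,P,\tau)$ is a tame triple.
\end{claim}

\begin{proof}
Since $J$ is projective, $P$ is free pro-$2$. For an odd prime $r$, the Sylow $r$-subgroups of $H$ are isomorphic to $\Z_r$. Hence $H$ is projective. The first condition of Definition \ref{def:tame} holds by construction.

Let $Q$ be a finite continuous quotient of $T$, let $J_Q=\ker(F\to Q)$, and let $V_Q$ be the maximal elementary abelian $2$-quotient of $J_Q$. This is the mod $2$ relation module of $Q$ with respect to two generators, so there is an exact sequence
\[
0\to V_Q\to\F_2[Q]^2\to\F_2[Q]\to\F_2\to0.
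\]
As $|Q|$ is odd, $V_Q\cong\F_2[Q]\oplus\F_2$ (this is Gasch\"utz's formula). The group $J_Q/J$ has odd order, so $J$ maps onto $V_Q$. Therefore $V_Q$ is an $A$-equivariant quotient of $P$.

Taking $Q=1$ gives the third condition. Given $\ell\in\Pi$, take $Q$ in which the image of $A$ has order divisible by $\ell$. The module $\F_2[Q]$ is free over the group algebra of this image, so it maps $A$-equivariantly onto $\F_2[A/A^\ell]$. This gives the second condition.
\end{proof}

\begin{claim}\label{claim:projective}
Every projective profinite group $G$ that maps continuously onto $F$ contains a coding element.
\end{claim}

\begin{proof}
There is a continuous epimorphism $\pi:G\to H$. Since $H$ is projective, we may regard $H$ as a closed subgroup of $G$ on which $\pi$ is the identity. We apply Lemma \ref{lem:criterion} to $\tau\in G$.

Let $B=Z(\Cent_G(\tau))$. We have $\pi(\Cent_G(\tau))=\Cent_H(\tau)$, so $\pi(B)\subseteq Z(\Cent_H(\tau))=A$, by Lemma \ref{lem:tame}. Since $A\subseteq B$, it follows that $B=A\times B'$, where $B'=B\cap\ker\pi$.

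Suppose that $B'_r\neq1$ for some prime $r$. The group $\Norm_H(A)$ contains $A$, $\Sigma$, and the non-trivial pro-$2$ group $\Cent_P(\tau)$. Hence it contains an element $w$ with $\langle w\rangle\cong\Z_r$. This element normalizes $\Cent_G(A)=\Cent_G(\tau)$, and so it normalizes $B'_r$. The closed subgroup $B'_r\rtimes\langle w\rangle$ of $G$ is free pro-$r$ and metabelian, so it is isomorphic to $\Z_r$. But it has the non-trivial closed subgroup $B'_r$ of infinite index, a contradiction. Thus $B=A$, which is the first hypothesis.

The second hypothesis holds by Lemma \ref{lem:tame}(2). An element $g\in\Norm_G(A)$ acts on $A$ in the same way as $\pi(g)\in\Norm_H(A)$. So the image of $\Norm_G(A)$ in $\Aut(A)$ is $\Sigma$, which is the third hypothesis. The fourth holds because $o(\ell_n)=n$.
\end{proof}

Claims \ref{claim:reduction}, \ref{claim:galois}, and \ref{claim:projective} together prove the theorem.
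\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor:theory} and \ref{cor:miller}]
For a sentence $\varphi$ of second order arithmetic, let $\varphi^*$ say that some tuple satisfies $\delta$ and that $\varphi$ holds in the structure it defines. The map $\varphi\mapsto\varphi^*$ is computable, and, for all $G\in\mathcal C$,
\[
G\models\varphi^*\quad\Longleftrightarrow\quad\SO\models\varphi.
\]
In the other direction, fix a computable copy of $\overline\Q$. For a number field $K$, the group $G_K$ is then an arithmetically definable group of permutations of $\N$. A free profinite group of finite rank is the group of compatible sequences in a computable inverse system of finite groups. In both cases the group is interpretable in $\SO$ without parameters. This proves Corollary \ref{cor:theory}.

Let $\Gamma\leq G_\Q$ have an enumeration definable in $\SO$. The satisfaction relation of $\Gamma$ is coded by the unique subset of $\N$ obeying Tarski's recursion, so the theory of $\Gamma$ is definable in $\SO$. If $\Gamma$ were elementarily equivalent to $G_\Q$, then $\{\varphi\mid\SO\models\varphi\}=\{\varphi\mid\Gamma\models\varphi^*\}$ would be definable in $\SO$, contrary to the undefinability of truth. Each of the three groups named in Corollary \ref{cor:miller} is definable in $\SO$ and consists of functions computable from Kleene's $\mathcal O$. Listing their indices gives a definable enumeration.
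\end{proof}

\section{Proof of Theorem \ref{thm:zeta}}

Let $K$ be a number field. For a place $\mathfrak P$ of $\overline K$, denote its decomposition and inertia groups in $G_K$ by $D_{\mathfrak P}$ and $I_{\mathfrak P}$. We use Geyer's theorem \cite{Ge} that every closed abelian subgroup of $G_K$ is procyclic. The following lemma is proved by Neukirch's argument; compare \cite[\S XII.1]{NSW}.

\begin{lemma}\label{lem:neukirch}
Let $\ell$ be an odd prime, and let $W=W_1\rtimes W_2$ be a non-abelian closed subgroup of $G_K$ with $W_1\cong W_2\cong\Z_\ell$. Then there is a finite place $\mathfrak P$, not above $\ell$, such that $W\subseteq D_{\mathfrak P}$ and $W_1\subseteq I_{\mathfrak P}$.
\end{lemma}

\begin{proof}
The pro-$\ell$ group $W$ acts trivially on $\mu_\ell$. We have $\dim H^1(W,\mu_\ell)\leq2$ and, by the Hochschild--Serre spectral sequence, $H^2(W,\mu_\ell)\neq0$. Apply the Hasse principle for Brauer groups to the number fields inside the fixed field of $W$, and pass to the limit. This gives a place $\mathfrak P$ with $H^2(W\cap D_{\mathfrak P},\mu_\ell)\neq0$. The place is finite because $\ell$ is odd.

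The group $W\cap D_{\mathfrak P}$ is not procyclic, so $W_1\cap D_{\mathfrak P}\neq1$. This subgroup is normal in $W$, and Theorem \ref{thm:local}(1) implies that $W\subseteq D_{\mathfrak P}$. Moreover, $[W,W]$ is open in $W_1$ and $D_{\mathfrak P}/I_{\mathfrak P}$ is torsion-free abelian, so $W_1\subseteq I_{\mathfrak P}$.

Suppose that $\mathfrak P$ lies above $\ell$. Then $W=G_E$ for an algebraic extension $E$ of $\Q_\ell$ containing $\mu_\ell$. The Brauer group of $E$ has non-zero $\ell$-torsion, so $\ell^\infty$ does not divide $[E:\Q_\ell]$. Hence there is a finite extension $k$ of $\Q_\ell(\mu_\ell)$ inside $E$ with $[E:k]$ prime to $\ell$. Then $k^\times/(k^\times)^\ell$ injects into $H^1(W,\mu_\ell)$. Its dimension is $[k:\Q_\ell]+2>2$, a contradiction.
\end{proof}

\begin{definition}
Let $\ell$ be an odd prime. An element $x\neq1$ of $G_K$ has \emph{type $\ell$} if there is $y$ normalizing $A(x)$ such that the subgroup $C=\{yby^{-1}b^{-1}\mid b\in A(x)\}$ satisfies $C\subseteq A(x)^\ell$ and $C\neq C^\ell$. Write $x\sim x'$ if some non-trivial element commutes with $x$ and with a conjugate of $x'$.
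\end{definition}

Both notions are first order, by formulas that do not depend on $K$.

\begin{proof}[Proof of Theorem \ref{thm:zeta}]
We show that the number of primes of $K$ above a given rational prime $p\geq5$ can be read from the theory of $G_K$.

\begin{claim}\label{claim:type}
If $x$ has type $\ell$, then $x\in D_{\mathfrak P}$ for a unique finite place $\mathfrak P$. This place is not above $\ell$, and $1\neq A(x)_\ell\subseteq I_{\mathfrak P}$. Conversely, if $\mathfrak P$ is a finite place not above $\ell$, then every $\tau\in I_{\mathfrak P}$ as in Claim \ref{claim:galois} has type $\ell$.
\end{claim}

\begin{proof}
Let $y$ be a witness for $x$. The group $A(x)$ is procyclic, $G_K$ has no $\ell$-torsion, and $C_\ell\neq1$. Hence $A(x)_\ell\cong\Z_\ell$, and $y$ acts on it as multiplication by some $\alpha\in1+\ell\Z_\ell$ with $\alpha\neq1$. The $\ell$-part $y_\ell$ of $y$ also acts by $\alpha$, and $\alpha$ has infinite order. So Lemma \ref{lem:neukirch} applies to $A(x)_\ell\rtimes\langle y_\ell\rangle$ and provides $\mathfrak P$. Since $x$ centralizes $A(x)_\ell$, it lies in $D_{\mathfrak P}$. Uniqueness follows from Theorem \ref{thm:local}(1).

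For the converse, $A(\tau)=\langle\tau\rangle$ has a non-trivial Sylow $\ell$-subgroup. By Claim \ref{claim:galois}, some $y$ acts on $A(\tau)$ as multiplication by $q^{\ell-1}$, and this $y$ is a witness.
\end{proof}

If $x$ has type $\ell$ for some $\ell$, let $\mathfrak p(x)$ be the prime of $K$ below the place given by Claim \ref{claim:type}. Every prime not above $3$ is $\mathfrak p(x)$ for some $x$ of type $3$.

\begin{claim}\label{claim:count}
Let $x$ have type $3$.
\begin{enumerate}
\item If $x'$ has type $3$, then $\mathfrak p(x)=\mathfrak p(x')$ if and only if $x\sim x'$.
\item For a prime $p\geq5$, $\mathfrak p(x)$ lies above $p$ if and only if there is no $x'$ of type $p$ with $x\sim x'$.
\end{enumerate}
\end{claim}

\begin{proof}
Let $x\in D_{\mathfrak P}$, and let $x'\in D_{\mathfrak P'}$ have any type. If $z\neq1$ commutes with $x$ and with $gx'g^{-1}$, then $z\in D_{\mathfrak P}\cap D_{g\mathfrak P'}$, so $\mathfrak P=g\mathfrak P'$. Thus $x\sim x'$ implies $\mathfrak p(x)=\mathfrak p(x')$. This gives one implication in each part, since $\mathfrak p(x')$ is not above $p$ when $x'$ has type $p$.

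Suppose that $x'$ has type $3$ and $\mathfrak p(x)=\mathfrak p(x')$. After conjugating $x'$, the groups $A(x)_3$ and $A(x')_3$ lie in the same Sylow $3$-subgroup of $I_{\mathfrak P}$. That subgroup is isomorphic to $\Z_3$, so they intersect non-trivially, and $x\sim x'$.

Suppose that $\mathfrak p(x)$ is not above $p$. By Sylow's theorem, we can choose $\tau\in I_{\mathfrak P}$ as in Claim \ref{claim:galois} with $A(x)_3\subseteq\langle\tau\rangle$. Then $\tau$ has type $p$, and $A(x)_3$ commutes with both $x$ and $\tau$.
\end{proof}

By Claim \ref{claim:count}, for every $p\geq5$ and every $m$ there is a sentence, independent of $K$, that holds in $G_K$ if and only if $K$ has exactly $m$ primes above $p$. Hence, if $G_K$ and $G_L$ are elementarily equivalent, then $K$ and $L$ have the same number of primes above each $p\geq5$.

Stuart and Perlis \cite{SP} showed that this implies $\zeta_K=\zeta_L$; we recall the argument. Let $Q$ be the Galois group of a finite Galois extension of $\Q$ containing $K$ and $L$, and let $Q_K,Q_L$ be the corresponding subgroups. By Chebotarev's density theorem, each cyclic subgroup of $Q$ has the same number of orbits on $Q/Q_K$ as on $Q/Q_L$. The number of orbits is the average number of fixed points, and all generators of a cyclic group have the same fixed points. By induction on the order of an element, the two permutation characters are equal. Therefore $\zeta_K=\zeta_L$. If $Q_K$ is normal, the common character vanishes outside $Q_K$, so $Q_L\subseteq Q_K$. The two subgroups have the same index, so $K\cong L$.
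\end{proof}

\end{document}
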